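\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\step}[2]{\medskip\noindent\textit{\textbf{Step #1.} #2}\smallskip}
\DeclareMathOperator{\diam}{diam}

\title{Failure of Ratner rigidity for the horocycle flows\\ of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Ratner and of Feldman and Ornstein, a measurable isomorphism between the horocycle flows of two closed negatively curved surfaces comes from a conjugacy of the geodesic flows. We show that this does not extend to general Anosov flows in dimension three. For every $r<2$ we construct arbitrarily many mixing, volume preserving $C^r$ Anosov flows on closed $3$-manifolds whose horocycle flows are all isomorphic, although no two of the Anosov flows are orbit equivalent. The manifolds need not be homeomorphic.
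\end{abstract}

\section{Introduction}

Horocycle flows are the basic example of measure preserving systems that remember the geometry they come from. Ratner discovered this for hyperbolic surfaces \cite{Ratner82}, and Feldman and Ornstein extended her theorem to variable curvature.

\begin{theorem}[\cite{Ratner82,FO87}]\label{thmFO}
Consider two closed oriented surfaces of negative curvature whose geodesic flows have the same entropy. Let $h_u$ and $h'_u$ be their horocycle flows, in the Margulis parametrization. Every measurable isomorphism from $h_u$ to $h'_u$ agrees almost everywhere with a topological conjugacy of the geodesic flows, followed by a time map of $h'_u$.
\end{theorem}

The statement makes sense well beyond geodesic flows. Every topologically mixing Anosov flow on a closed $3$-manifold with orientable unstable bundle has a horocycle flow, and this flow is uniquely ergodic \cite{Marcus75,BM77}. One can therefore ask whether the isomorphism class of the horocycle flow always determines the Anosov flow.

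The topological version of this problem has a positive answer. For geodesic flows it is due to Marcus and Abe \cite{Marcus83,Abe95}. Burniol Clotet proved that every transitive $C^1$ Anosov flow in dimension three is determined, up to conjugacy and rescaling, by the topological type of its strong unstable foliation \cite{BC25}. Gogolev obtained extensions to higher dimensions \cite{Gogolev26}. To our knowledge, the measurable problem has remained open. We answer it in the negative.

\begin{theorem}\label{main}
Let $1<r<2$ and $N\ge1$. There exist topologically mixing, volume preserving $C^r$ Anosov flows $\varphi^0_t,\dots,\varphi^N_t$ on closed $3$-manifolds $M_0,\dots,M_N$, with orientable unstable bundles, such that:
\begin{enumerate}
\item their horocycle flows are all measurably isomorphic;
\item no two of the Anosov flows are orbit equivalent;
\item no two of the strong unstable foliations are topologically equivalent, even after passing to finite covers;
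\item $M_1,\dots,M_N$ are orientable and $M_0$ is not.
\end{enumerate}
\end{theorem}

Thus topological and measurable rigidity, which both hold for geodesic flows, separate in the class of Anosov flows. The isomorphisms are explicit. They are defined outside finitely many weak unstable leaves, and they also intertwine the Anosov flows. By a volume we mean a measure with positive H\"older density. Our construction gives no example of class $C^2$, and we make no claim about that case.

The examples come from a hyperbolic group $\Gamma$ whose boundary is filled by an equivariant closed curve in several different ways. We write the Hopf coordinates of the geodesic flow of $\Gamma$, with the forward endpoint ranging over one of these circles and the backward endpoint over another. The quotient is a closed $3$-manifold. Up to a null set its horocycle flow only sees the first circle, while its topology depends on both. At first the flow is only continuous. The main analytic step is to make it of class $C^r$ without changing its parametrization.

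The closest earlier construction is that of Fenley, Mann and Potrie \cite{FMP26}, who use one equivariant sphere-filling curve to build Anosov flows on $4$-manifolds. Like them, we make the action on the circle differentiable by pulling back a conformal measure, an idea that they attribute to Tholozan. The smoothing argument is a converse to Sinai's reduction of two-sided potentials to one-sided ones \cite{Sinai72}. Its first step describes the flow space by pairs of points on a leaf, as in \cite{BFM25}. Our groups are fundamental groups of surfaces glued along short geodesics. The observation that their critical exponent is close to $1$ goes back to Pansu, see \cite{BK05}.

\section{Background}

Let $M$ be a closed connected manifold. A flow $\varphi_t$ on $M$ is of class $C^r$ if the map $(t,p)\mapsto\varphi_t(p)$ is. For $1<r<2$ this means that its derivative is locally $(r-1)$-H\"older. A nonsingular $C^1$ flow with generator $X$ is Anosov if there is a continuous invariant splitting $TM=E^s\oplus\R X\oplus E^u$ with $E^s$ uniformly contracted and $E^u$ uniformly expanded.

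We use the standard fact that it suffices to find such a splitting of the normal bundle $TM/\R X$. Indeed, the two summands then lift to invariant subbundles of $TM$, which are graphs given by convergent geometric series. We also recall that an orbit equivalence between Anosov flows preserves the pair of weak foliations.

\begin{theorem}[{\cite[Theorem 1.8]{Plante72}}]\label{plante}
A transitive Anosov flow is either topologically mixing or a suspension with constant roof.
\end{theorem}

Let $\varphi_t$ be a topologically mixing Anosov flow on a $3$-manifold, with $E^u$ orientable. A \emph{horocycle flow} of $\varphi_t$ is a continuous flow $h_u$ whose orbits are the strong unstable leaves, and which satisfies
\[
\varphi_t\circ h_u=h_{e^{ct}u}\circ\varphi_t
\]
for some $c>0$. It exists, it is unique up to a linear change of time, and it has a unique invariant probability measure \cite{Marcus75,BM77}. Measurable isomorphisms refer to this measure.

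The next theorem is needed only for the third item of Theorem \ref{main}.

\begin{theorem}[{\cite[Theorem 1.2]{BC25}}]\label{thmBC}
Let $\varphi_t$ and $\varphi'_t$ be transitive $C^1$ Anosov flows on closed $3$-manifolds. If a homeomorphism sends the strong unstable foliation of $\varphi_t$ to that of $\varphi'_t$, then $\varphi_t$ is topologically conjugate to $\varphi'_{ct}$ for some $c>0$.
\end{theorem}

We now turn to boundaries. Let $\Gamma$ be a non-elementary torsion-free group acting properly, cocompactly and isometrically on a proper $\mathrm{CAT}(-1)$ space $(Z,d_Z)$. Fix $o\in Z$. The critical exponent $\delta$ is the exponential growth rate of the orbit $\Gamma o$. For $\xi\in\partial Z$ and $g\in\Gamma$ put
\[
b_\xi(p,p')=\lim_{z\to\xi}\big(d_Z(p,z)-d_Z(p',z)\big),\qquad Dg(\xi)=e^{b_\xi(o,g^{-1}o)}\le e^{d_Z(o,go)}.
\]
The Gromov product $(\xi|\eta)_o$ differs by a bounded amount from the distance between $o$ and the geodesic joining $\xi$ to $\eta$.

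\begin{theorem}[\cite{Bourdon95,Roblin03}]\label{boundary}
The formula $d(\xi,\eta)=e^{-(\xi|\eta)_o}$ defines a metric on $\partial Z$, and
\begin{equation}\label{meanvalue}
d(g\xi,g\eta)^2=Dg(\xi)\,Dg(\eta)\,d(\xi,\eta)^2 .
\end{equation}
There is a probability measure $\nu$ on $\partial Z$, with full support and no atoms, such that $\nu(gE)=\int_E(Dg)^\delta\,d\nu$ for all Borel sets $E$. The action of $\Gamma$ on $(\partial Z\times\partial Z,\nu\times\nu)$ is ergodic.
\end{theorem}

By \eqref{meanvalue} each $g$ is bi-Lipschitz. Solving \eqref{meanvalue} for $Dg(\xi)$ with $\eta$ fixed, we see that $\log Dg$ is Lipschitz.

Let $\partial^2Z$ be the set of pairs of distinct boundary points. A parametrized geodesic $\gamma$ going from $\eta$ to $\xi$ is determined by $(\xi,\eta,t)\in\partial^2Z\times\R$, where $t=\delta\, b_\xi(o,\gamma(0))$. In these coordinates $\Gamma$ acts by
\begin{equation}\label{hopf}
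g(\xi,\eta,t)=(g\xi,\ g\eta,\ t-\delta\log Dg(\xi)).
\end{equation}
This action is free, proper and cocompact.

\section{Proof of the non-rigidity}

\subsection{The flow associated with two circles}

Let $\Gamma$ and $Z$ be as above. A \emph{filling circle} is a circle $S$ with an action of $\Gamma$ by homeomorphisms, together with a continuous equivariant surjection $f:S\to\partial Z$, such that:
\begin{itemize}
\item $f$ is injective outside a countable set;
\item the image of every nondegenerate arc has nonempty interior.
\end{itemize}
Then $E\mapsto\nu(f(E))$ is a Borel probability measure on $S$, with full support and no atoms. We use it as arc length, which identifies $S$ with $\R/\Z$.

Fix $0<\alpha<1$ with $\alpha\le1/\delta$. The letter $C$ denotes constants whose value may change.

\begin{lemma}\label{holder}
The map $f$ is $\alpha$-H\"older. The group $\Gamma$ acts on $S$ by $C^{1+\alpha}$ diffeomorphisms, and $|g'(x)|=Dg(f(x))^\delta$.
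\end{lemma}

\begin{proof}
For every arc $I$ we have
\begin{equation}\label{length}
|gI|=\int_I Dg(f(x))^\delta\,dx .
\end{equation}
Suppose that the endpoints of $I$ have distinct images $\xi$ and $\eta$. By cocompactness, there is $g\in\Gamma$ such that $g^{-1}o$ is at bounded distance from the projection of $o$ to the geodesic joining $\xi$ to $\eta$. Then $d(g\xi,g\eta)\ge 1/C$, and $Dg\le C/d(\xi,\eta)$ everywhere. Since $f$ is uniformly continuous, the first inequality bounds $|gI|$ from below. The second one and \eqref{length} then give $d(\xi,\eta)^\delta\le C|I|$. So $f$ is $\alpha$-H\"older. The integrand in \eqref{length} is therefore positive and $\alpha$-H\"older, which proves the rest.
\end{proof}

Let $(S_1,f_1)$ and $(S_2,f_2)$ be two filling circles. \emph{We always assume that $S_1$ is oriented and that $\Gamma$ preserves its orientation.} Define
\[
\cO=\{(x,y)\in S_1\times S_2: f_1(x)\ne f_2(y)\},\qquad \rho(x,y)=d(f_1(x),f_2(y))^{-2\delta}.
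\]
The set $\cO$ is open in the torus, and $\log\rho$ is $\alpha$-H\"older on its compact subsets. Equation \eqref{meanvalue} becomes
\begin{equation}\label{rho}
\rho(gx,gy)\,|g'(x)|\,|g'(y)|=\rho(x,y).
\end{equation}
We let $\Gamma$ act on $\cO\times\R$ by
\[
g(x,y,t)=(gx,\ gy,\ t-\log|g'(x)|).
\]
The map $f_1\times f_2\times\mathrm{id}:\cO\times\R\to\partial^2Z\times\R$ is proper, and it is equivariant for the action \eqref{hopf}. Hence the action on $\cO\times\R$ is free, proper and cocompact, and
\[
M=M(S_1,S_2)=\Gamma\backslash(\cO\times\R)
\]
is a closed topological $3$-manifold. Translation in $t$ induces a flow $\varphi_t$ on $M$. By \eqref{rho}, the measure $\rho\,dx\,dy\,dt$ descends to a finite $\varphi_t$-invariant measure $m$ of full support. It is ergodic by Theorem \ref{boundary}. In particular $\varphi_t$ is transitive and $M$ is connected.

We define a second flow $h_u$. Put $v=e^{-t}\rho(x,y)$. In the coordinates $(x,y,v)$, the flow $h_u$ keeps $y$ and $v$ fixed and moves $x$ according to
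\begin{equation}\label{ode}
\frac{dx}{du}=e^{-t}=\frac{v}{\rho(x,y)} .
\end{equation}
The right hand side is continuous and positive, so separation of variables gives a continuous local flow. An element $g\in\Gamma$ sends $v$ to $v/|g'(y)|$ and preserves the form $e^t dx$. Thus the local flow commutes with $\Gamma$. It descends to the compact space $M$, and so it is complete. Equation \eqref{ode} gives
\begin{equation}\label{commutation}
\varphi_t\circ h_u=h_{e^tu}\circ\varphi_t .
\end{equation}
In the same coordinates $m=(\rho/v)\,dx\,dy\,dv$, and $du=(\rho/v)\,dx$ along orbits. Therefore $h_u$ preserves $m$.

\begin{lemma}\label{iso}
Up to measurable isomorphism, the system $(M(S_1,S_2),m,\varphi_t,h_u)$ does not depend on $S_2$.
\end{lemma}

\begin{proof}
Let $(S_3,f_3)$ be another filling circle. Let $E\subset\partial Z$ be the set of points with more than one preimage under $f_2$ or under $f_3$. It is countable and $\Gamma$-invariant, and so are its preimages. The map $f_3^{-1}\circ f_2$ is an equivariant, length preserving Borel bijection from $S_2\setminus f_2^{-1}(E)$ to $S_3\setminus f_3^{-1}(E)$. Hence
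\[
(x,y,t)\longmapsto(x,\ f_3^{-1}(f_2(y)),\ t)
\]
induces a bijection between invariant subsets of full measure of $M(S_1,S_2)$ and $M(S_1,S_3)$. The function $\rho$ depends on $y$ only through its image in $\partial Z$. So this bijection preserves $m$ and commutes with both flows.
\end{proof}

\subsection{Smoothing the flow}

The action of $\Gamma$ is of class $C^{1+\alpha}$ in the coordinates $x$ and $y$, but the cocycle $\log|g'(x)|$ is only $\alpha$-H\"older. The key result says that its regularity can be almost doubled by adding a coboundary that depends on both variables.

\begin{proposition}\label{key}
Let $1<r<2\alpha$. There is a continuous function $\beta:\cO\to\R$ such that, for every $g\in\Gamma$, the function
\[
-\log|g'(x)|+\beta(gx,gy)-\beta(x,y)
\]
is of class $C^r$ on $\cO$.
\end{proposition}

\begin{proof}
We will split the cocycle into terms that oscillate at scale $e^{-k}$ in the variable $x$. We then push the $k$-th term along the flow for time $k/2$, after which it oscillates at scale about $e^{-k/2}$ in both variables. Fix $0<\varepsilon<1$ with $r(1+\varepsilon)<2\alpha$, and note that $r<1+\alpha$.

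\step{1}{There are coordinates $(x,y,s)\in\cO\times\R$ in which $\Gamma$ acts by
\[
g(x,y,s)=(gx,\ gy,\ s+c_g(x,y)),
\]
with $c_g$ of class $C^{1+\alpha}$, and in which $1-\varepsilon\le\partial t/\partial s\le1+\varepsilon$.}

For $p=(x,y,t)$, let $z\in S_1$ be the first coordinate of $h_1(p)$. By \eqref{ode},
\[
t=\log\rho(x,y)-\log\int_x^z\rho(w,y)\,dw ,
\]
where the integral is over the positively oriented arc $[x,z]$. This arc is not the whole circle, because $f_1$ is onto. Thus $p\mapsto(x,y,z)$ is a homeomorphism onto the open set
\[
\Omega=\{(x,y,z)\in S_1\times S_2\times S_1 : z\ne x,\ [x,z]\times\{y\}\subset\cO\}.
\]
It is equivariant for the diagonal action, which is of class $C^{1+\alpha}$. The orbits of $\varphi_t$ are the fibers of $\Omega\to\cO$, and $\partial t/\partial z$ is continuous and nonzero.

Choose a continuous, compactly supported function $\kappa_0$ on $\Omega$ with $\sum_g\kappa_0\circ g=1$. Along the fibers we have $dt=\sum_g g^*(\kappa_0\,\frac{\partial t}{\partial z}\,dz)$. Approximate $\kappa_0\frac{\partial t}{\partial z}$ uniformly by a smooth function $\kappa$, supported in a fixed compact set. Then $\omega=\sum_gg^*(\kappa\,dz)$ is an invariant $1$-form along the fibers. If the approximation is good enough, $1-\varepsilon\le dt/\omega\le1+\varepsilon$.

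The fibers are intervals, so $\Omega\to\cO$ has a smooth section $p_0=p_0(x,y)$, and $\kappa\,dz$ has a smooth fiberwise primitive $K$. Put
\[
s(p)=\int_{p_0}^p\omega=\sum_{g\in\Gamma}\big(K(gp)-K(gp_0)\big).
\]
The sum is locally finite, so $s$ is of class $C^{1+\alpha}$. Moreover $\partial s/\partial z\ne0$, and $s$ maps each fiber onto $\R$. Since $\omega$ is invariant, $s(gp)-s(p)$ depends only on $(x,y)$. This proves Step 1.

\medskip
For the rest of the proof we use the $C^{1+\alpha}$ structure on $M$ given by these coordinates. Let $\psi_s$ be the flow given by translation in $s$. The forms $dx$ and $dy$ vanish on its direction, and
\begin{equation}\label{metric}
e^{2t}\,dx^2+e^{-2t}\rho(x,y)^2\,dy^2
\end{equation}
is a continuous $\Gamma$-invariant metric on its normal bundle. In this metric, the derivative of $\psi_s$ has norm at most $e^{(1+\varepsilon)|s|}$. Since the generator of $\psi_s$ is invariant, summing a geometric series gives
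\begin{equation}\label{growth}
\norm{D\psi_s}\le Ce^{(1+\varepsilon)|s|}
\end{equation}
on all of $TM$.

\step{2}{Decomposition of the cocycle into scales.}

Take a smooth, compactly supported function $\chi_0\ge0$ of $(x,y,s)$ with $\sum_g\chi_0\circ g>0$, and let $\chi=\chi_0/\sum_g\chi_0\circ g$. Since $\partial_s$ commutes with $\Gamma$, both $\chi$ and $\partial_s\chi$ are of class $C^{1+\alpha}$. The function
\[
H(p)=\sum_g\chi(gp)\,t(gp)
\]
is continuous and $\Gamma$-invariant, and $t(p)-H(p)=\sum_g\chi(gp)\log|g'(x)|$. Let
\[
A(p)=\partial_s(t-H)(p)=\sum_g(\partial_s\chi)(gp)\log|g'(x)| .
\]
The function $A$ is $\Gamma$-invariant, because $t(gp)-t(p)$ does not depend on $s$. Only finitely many terms of the last sum are nonzero on the support of $\chi$. So we can write
\[
\chi(p)A(p)=\sum_{j=1}^Ju_j(p)\,a_j(x),
\]
where the $u_j$ are compactly supported and of class $C^{1+\alpha}$, and the $a_j$ are $\alpha$-H\"older functions on $S_1$.

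Mollify $a_j$ at the scales $e^{-k}$ and take successive differences. This gives $a_j=\sum_{k\ge0}a_{j,k}$, with $a_{j,k}$ smooth and
\begin{equation}\label{LP}
\big\lVert a_{j,k}^{(i)}\big\rVert_\infty\le Ce^{(i-\alpha)k},\qquad i=0,1,2 .
\end{equation}
Since $A=\sum_g(\chi A)\circ g$, we obtain $A=\sum_kA_k$, where
\[
A_k(p)=\sum_{g}\sum_j u_j(gp)\,a_{j,k}(gx).
\]
Each $A_k$ is $\Gamma$-invariant, and $\norm{A_k}_\infty\le Ce^{-\alpha k}$.

\step{3}{The series $B=\sum_kB_k$, where $B_k=A_k\circ\psi_{-k/2}$, converges in $C^r(M)$.}

Fix $k$ and put $\lambda=e^{(1+\varepsilon)k/2}$. Let $U$ be a coordinate cube of side $c/\lambda$, with $c$ a small constant, centered in a fixed compact set that projects onto $M$. The constants below do not depend on $k$ or $U$. We have
\[
B_k(p)=\sum_g\sum_ju_j(g\psi_{-k/2}p)\,a_{j,k}(gx).
\]
By \eqref{growth}, the set $\psi_{-k/2}U$ has bounded diameter in a metric lifted from $M$. So a bounded number of elements $g$ contribute on $U$, and for each of them $g\psi_{-k/2}U$ lies in a fixed compact set. Fix such a $g$. We claim that both functions
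\[
F=u_j\circ g\circ\psi_{-k/2}\qquad\text{and}\qquad F=e^{\alpha k}a_{j,k}(gx)
\]
satisfy, for $p,p'\in U$,
\begin{equation}\label{frequency}
|F|\le C,\qquad |DF|\le C\lambda,\qquad |DF(p)-DF(p')|\le C\lambda^{1+\alpha}|p-p'|^\alpha .
\end{equation}

For the first function, the first two bounds follow from \eqref{growth}. For the third one, write $\psi_{-k/2}$ as a composition of $k$ copies of $\psi_{-1/2}$. The orbits of $p$ and $p'$ stay close during this time, so we may use the same charts for both. Comparing the two products of derivatives one factor at a time, we bound their difference by
\[
C\sum_{i<k}e^{(1+\varepsilon)(k-i)/2}\,\big(e^{(1+\varepsilon)i/2}|p-p'|\big)^\alpha\, e^{(1+\varepsilon)i/2}\le C\lambda^{1+\alpha}|p-p'|^\alpha .
\]
The chain rule now gives \eqref{frequency}.

For the second function, observe that
\[
t(g\psi_{-k/2}p)=t(\psi_{-k/2}p)-\log|g'(x)|
\]
is bounded on $U$, while $t(\psi_{-k/2}p)\le C-(1-\varepsilon)k/2$ by Step 1. Hence, on $U$,
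\begin{equation}\label{contraction}
|g'(x)|\le Ce^{-(1-\varepsilon)k/2}=C\lambda e^{-k}.
\end{equation}
Next, keep $y$ fixed and use \eqref{rho} in the form
\[
\log|g'(x)|=\log\rho(x,y)-\log\rho(gx,gy)-\log|g'(y)| .
\]
The points $(x,y)$ and $(gx,gy)$ stay in a fixed compact subset of $\cO$, and $|g'(x)|\le C$. So $\log|g'(x)|$ is $\alpha$-H\"older on $U$ with a uniform constant. Together with \eqref{LP} and \eqref{contraction}, this gives $|F|\le C$, $|F'|\le C\lambda$ and
\[
|F'(x)-F'(x')|\le C\big(\lambda^2|x-x'|+\lambda|x-x'|^\alpha\big).
\]
As $\lambda|x-x'|\le c$, the claim follows.

The bounds \eqref{frequency} pass to products and to sums of boundedly many terms. So they hold for $F=e^{\alpha k}B_k$. Since $r-1<\alpha$, we deduce
\[
|DB_k(p)-DB_k(p')|\le Ce^{-\alpha k}\lambda^r|p-p'|^{r-1}
\]
whenever $|p-p'|\le c/(2\lambda)$. For larger distances the same inequality follows from the bound on $|DB_k|$. Therefore
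\[
\norm{B_k}_{C^r}\le Ce^{(r(1+\varepsilon)/2-\alpha)k},
\]
which is summable by the choice of $\varepsilon$.

\step{4}{Construction of $\beta$.}

The series
\[
H_1=\sum_k\int_{-k/2}^0A_k\circ\psi_s\,ds
\]
converges uniformly to a continuous $\Gamma$-invariant function, and $\partial_sH_1=A-B$. Thus $\tau=t-H-H_1$ satisfies $\partial_s\tau=B$. Let $\beta(x,y)$ be the value of $-\tau$ at $s=0$. Then
\[
(\tau+\beta)(x,y,s)=\int_0^sB(x,y,s')\,ds'
\]
is of class $C^r$ by Step 3. Since $H$ and $H_1$ are invariant,
\[
(\tau+\beta)\circ g-(\tau+\beta)=-\log|g'(x)|+\beta(gx,gy)-\beta(x,y).
\]
The left hand side is of class $C^r$, which proves the proposition.
\end{proof}

\begin{proposition}\label{anosov}
Let $1<r<\min(2,2/\delta)$. Then $M(S_1,S_2)$ has a smooth structure in which $\varphi_t$ is a transitive $C^r$ Anosov flow and $m$ is a volume. The strong unstable leaves are the orbits of $h_u$. The weak stable and weak unstable foliations are given locally by $x=\mathrm{const}$ and $y=\mathrm{const}$.
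\end{proposition}

\begin{proof}
Choose $\alpha$ with $r<2\alpha<\min(2,2/\delta)$, and let $\beta$ be given by Proposition \ref{key}. In the coordinates $(x,y,t+\beta(x,y))$, the group $\Gamma$ acts by $C^r$ diffeomorphisms, the flow $\varphi_t$ is translation in the last coordinate, and $m$ has density $\rho$. This gives a $C^r$ atlas on $M$, and we take a compatible smooth structure.

On the normal bundle of the flow, with the metric \eqref{metric}, the map $\varphi_t$ multiplies lengths by $e^t$ in the direction of $x$ and by $e^{-t}$ in the direction of $y$. So the flow is Anosov, with the stated weak foliations. By \eqref{commutation}, short orbit segments of $h_u$ lie in local strong unstable manifolds. Hence the orbits of $h_u$ are open subsets of the strong unstable leaves. As the leaves are connected, each of them is a single orbit.
\end{proof}

\subsection{A group with many filling circles}

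Let $q\ge4$ be even. Let $P$ be an oriented hyperbolic pair of pants whose three boundary geodesics have length $\ell$. Take $q$ copies of $P$, called \emph{pages} and labelled by $\Z/q\Z$, and glue them all together by the identity of $\partial P$. The resulting compact space is locally $\mathrm{CAT}(-1)$ \cite[Chapter II.11]{BH99}. It has three \emph{singular curves}, oriented as the boundary of $P$. From now on $Z$ is its universal cover and $\Gamma$ its fundamental group.

We call \emph{lines} the lifts of the singular curves and \emph{chambers} the lifts of the pages. A line $l$ has a positive end $l^+$ and a negative end $l^-$, and it bounds one chamber of each label. Lines and chambers are the vertices of a tree $\mathcal T$, with edges given by incidence. Each chamber $W$ is a copy of the universal cover $\widetilde P\subset\Hyp^2$. Its ideal boundary $\partial_\infty W$ is a Cantor set. Distinct boundary lines of $W$ are at distance at least some $w>0$, and by the collar lemma we can take $w\to\infty$ as $\ell\to0$. We place $o$ in the interior of a chamber.

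\begin{lemma}\label{exponent}
We have $\delta\le1+\log(q-1)/w$.
\end{lemma}

\begin{proof}
Tile $\Hyp^2$ by reflecting $\widetilde P$ repeatedly in its sides. Send the chamber of $o$ to $\widetilde P$, and continue outwards along $\mathcal T$: the $q-1$ new chambers beyond a line all go to the tile beyond the image of that line. This defines a $1$-Lipschitz map $Z\to\Hyp^2$ which is isometric on each chamber. A tile separated from $\widetilde P$ by $i$ sides is the image of $(q-1)^i$ chambers. If it is within distance $R$ of the image of $o$, then $i\le1+R/w$. So the ball of radius $R$ about $o$ has area at most $C(q-1)^{R/w}e^R$. By cocompactness, $\delta$ is the growth rate of this area.
\end{proof}

A \emph{wiring} is a pair $\mu=(\mu^+,\mu^-)$ of perfect matchings of the set of labels whose union is a single cycle of length $q$. This cycle is bipartite, so a wiring splits the labels into two classes.

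\begin{proposition}\label{circles}
Choose a wiring for each singular curve. There is a filling circle $(S,f)$ with the following properties.
\begin{enumerate}
\item A point of $\partial Z$ which is not an end of a line has exactly one preimage.
\item Let $l$ be a line with wiring $\mu$. The preimages of $l^\pm$ are indexed by the pairs in $\mu^\pm$, and the stabilizer of $l$ fixes each of them. They cut $S$ into $q$ open arcs $I_i$. The endpoints of $I_i$ are the two pairs containing $i$. The set $f(I_i)$ is the ideal boundary of the component of $Z\setminus l$ with label $i$, minus $\{l^+,l^-\}$.
\item The group $\Gamma$ preserves the orientation of $S$ if and only if the three wirings split the labels into the same two classes.
\end{enumerate}
\end{proposition}

\begin{proof}
Cut $Z$ along all its lines. For each line $l$, with wiring $\mu$, take an ideal hyperbolic $q$-gon $Q_l$. Label its sides in the cyclic order given by $\mu^+\cup\mu^-$. Its vertices then correspond alternately to the pairs in $\mu^+$ and in $\mu^-$. Glue side $i$ to the copy of $l$ in the adjacent chamber of label $i$, by any isometry that sends $l^\pm$ to the vertex in $\mu^\pm$.

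We obtain a simply connected hyperbolic surface $\Pi$ without boundary, made of convex pieces arranged along the tree $\mathcal T$. Distinct polygons are at distance at least $w$. So a ball of radius $w/3$ meets at most $q+1$ pieces, and $\Pi$ is complete. Hence $\Pi$ is isometric to $\Hyp^2$. Let $S$ be its circle at infinity.

In both $\Pi$ and $Z$, an ideal point either lies in $\partial_\infty W$ for some chamber $W$, or is determined by an end of $\mathcal T$. Since successive lines along a ray of $\mathcal T$ are at distance at least $w$, each end determines exactly one ideal point. This point lies in no $\partial_\infty W$ and comes from no other end. In $\Pi$, distinct chambers share ideal points only at vertices of polygons. In $Z$, they share only the ends of a common line.

So the identity maps of the sets $\partial_\infty W$ and of the set of ends of $\mathcal T$ define a surjection $f:S\to\partial Z$. The group $\Gamma$ permutes chambers and ends, and it respects labels, wirings and the orientations of lines. It therefore acts on the set $S$, and $f$ is equivariant. Items 1 and 2 hold by construction.

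We check continuity. Call \emph{outer arc} of $l$ each of the $q-1$ closed arcs of $S$ cut off by a side of $Q_l$ that does not face $o$. We claim that a map $F$ from $S$ to a metric space is continuous provided that:
\begin{itemize}
\item $F$ is continuous on each $\partial_\infty W$;
\item the images of the outer arcs of $l$ have diameter tending to $0$ as $l$ leaves every finite set of lines.
\end{itemize}
A point given by an end of $\mathcal T$ is interior to outer arcs of infinitely many lines, so $F$ is continuous there. Let $x$ be any other point, and let $x_i\to x$ from one side. There is a chamber $W$ such that $\partial_\infty W$ accumulates on $x$ from that side. Indeed, if $x$ is a vertex, the two chambers at $x$ serve for the two sides; otherwise the chamber of $x$ serves for both. By the first condition we may assume $x_i\notin\partial_\infty W$, so that $x_i$ lies behind a boundary line $l_i$ of $W$. Each line occurs finitely often. Let $x_i'\in\partial_\infty W$ be an endpoint of $l_i$. Then $x'_i\to x$, so $F(x_i')\to F(x)$. For large $i$, the points $x_i$ and $x_i'$ are joined by a chain of at most $q-1$ outer arcs of $l_i$. Thus $F(x_i)\to F(x)$, which proves the claim.

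The claim applies to $f$. The image of an outer arc of $l$ is the ideal boundary of a convex set at distance $d_Z(o,l)$ from $o$, so it has diameter at most $Ce^{-d_Z(o,l)}$. The claim also applies to each $g\in\Gamma$ acting on $S$, because the pieces of $\Pi$ form a locally finite family. Every open arc of $S$ contains an outer arc, and by item 2 the image of an outer arc contains a nonempty open set. So $(S,f)$ is a filling circle.

Finally, orient $\Pi$. Let $\epsilon(W)=\pm1$ record whether this orientation agrees on $W$ with the one lifted from $P$. Two adjacent sides of $Q_l$ both point towards their common vertex, or both away from it. So the chambers glued to them have opposite signs. An element $g$ preserves the orientation of $S$ exactly when it preserves the cyclic order of $\partial_\infty W$, that is, when $\epsilon(gW)=\epsilon(W)$. Hence $\Gamma$ preserves the orientation if and only if $\epsilon(W)$ depends only on the label of $W$. In that case $\epsilon$ gives the two classes of all three wirings. Conversely, suppose that the classes agree, and encode them by a sign on the labels. The product of this sign with $\epsilon$ is constant around each polygon, hence constant. This proves item 3.
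\end{proof}

\subsection{Telling the flows apart}

Consider an Anosov flow on a closed $3$-manifold. The orbit space of its lift to the universal cover carries a stable and an unstable foliation by lines. A \emph{quadrant} at a point of this space is the choice of an open stable half-leaf and an open unstable half-leaf issuing from it. We call the quadrant \emph{full} if every unstable leaf that meets the stable half-leaf intersects every stable leaf that meets the unstable half-leaf.

The \emph{valence} of a periodic orbit is the number of full quadrants at any of its lifts. It lies between $0$ and $4$. It is preserved by orbit equivalences, and by lifting to finite covers.

Let $S_1$ and $S_2$ be given by Proposition \ref{circles}, and suppose $\delta<2$, so that $\varphi_t$ is an Anosov flow on $M(S_1,S_2)$. Its periodic orbits correspond to the $\Gamma$-orbits of points $(x,y)\in\cO$ with nontrivial stabilizer. For such a point, $f_1(x)$ and $f_2(y)$ are the two fixed points of an element of $\Gamma$. So either they are the two ends of a line, or neither is an end of a line. In the first case we call the periodic orbit \emph{singular}.

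Suppose that a singular curve has wiring $\mu$ for $S_1$ and wiring $\theta$ for $S_2$. By Proposition \ref{circles}, the singular orbits over this curve are indexed by
\begin{equation}\label{pairs}
(a,b)\in(\mu^+\times\theta^-)\sqcup(\mu^-\times\theta^+).
\end{equation}
They all have period $\delta\ell$.

\begin{lemma}\label{valence}
The singular orbit $(a,b)$ has valence $4-|a\cap b|$. Every other periodic orbit has valence at most $2$.
\end{lemma}

\begin{proof}
The orbit space is the universal cover of a component of $\cO$. The half-leaves of a quadrant at a lift of $(x,y)$ project homeomorphically to sets $I\times\{y\}$ and $\{x\}\times J$, where $I$ and $J$ are open arcs. If $I\times J\subset\cO$, this rectangle lifts together with its two sides, and the quadrant is full. If some $(x',y')\in I\times J$ is not in $\cO$, then the corresponding two leaves cannot meet, since a common point would project to $(x',y')$. So the quadrant is full if and only if
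\[
f_1(I)\cap f_2(J)=\emptyset .
\]

For the singular orbit $(a,b)$, the arc $I$ is one of the two arcs with a label $i\in a$, and $J$ is one of the two arcs with a label $j\in b$. By Proposition \ref{circles}, their images are disjoint exactly when $i\ne j$. This gives the first statement.

For any other periodic orbit, $f_1(x)$ and $f_2(y)$ have one preimage in each circle. The images of the two possible arcs $J$ then cover $\partial Z\setminus\{f_1(x),f_2(y)\}$, and this set contains $f_1(I)$. So each of the two arcs $I$ belongs to at most one full quadrant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=2N$ and $q=2n$. By Lemma \ref{exponent}, we can choose $\ell$ so small that $r<2/\delta$. Consider the wiring $\mu$ given by
\[
\mu^+=\big\{\{2i,2i+1\}:0\le i<n\big\},\qquad \mu^-=\big\{\{2i-1,2i\}:0\le i<n\big\}.
\]
Let $S$ be the filling circle obtained by using $\mu$ on all three singular curves. The group $\Gamma$ preserves its orientation.

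For $0\le j\le N$, let $\sigma_j$ be the product of the transpositions $(4i,4i+1)$ with $0\le i<j$. Define a wiring $\theta_j$ by
\[
\theta_j^-=\sigma_j(\mu^+)=\mu^+,\qquad\theta_j^+=\sigma_j(\mu^-).
\]
For $1\le j\le N$, let $S^{(j)}$ be the filling circle with wirings $(\theta_j,\theta_j,\theta_j)$. Let $S^{(0)}$ be the one with wirings $(\theta_1,\theta_0,\theta_0)$. We set
\[
M_j=M(S,S^{(j)}),\qquad 0\le j\le N .
\]
By Proposition \ref{anosov}, the flow $\varphi^j_t$ on $M_j$ is a transitive, volume preserving $C^r$ Anosov flow with orientable unstable bundle.

Every nontrivial $g\in\Gamma$ fixes the preimages of its two fixed points in $\partial Z$, by Proposition \ref{circles}. So $\delta$ times the translation length of $g$ is a period of $\varphi^j_t$. The lengths of the closed geodesics of $P$ generate a dense subgroup of $\R$ \cite{Dalbo99}. Hence $\varphi_t^j$ is not a suspension with constant roof, and it is topologically mixing by Theorem \ref{plante}. By \eqref{commutation} and Proposition \ref{anosov}, $h_u$ is its horocycle flow. The invariant probability measure of $h_u$ is the normalization of $m$. Item 1 now follows from Lemma \ref{iso}.

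We count the orbits \eqref{pairs} over a singular curve with wirings $\mu$ and $\theta_j$. There are $2n^2$ of them. In $\mu^+\times\theta_j^-$, we have $a=b$ in $n$ cases, and $a\cap b=\emptyset$ otherwise. The matching $\theta_j^+$ shares $n-2j$ pairs with $\mu^-$, and each of its other $2j$ pairs meets two pairs of $\mu^-$ in one point. By Lemma \ref{valence}, there are $4j$ orbits of valence $3$ and $2n^2-2n-2j$ orbits of valence $4$.

Put $k_0=1$, and $k_j=3j$ for $j\ge1$. Summing over the three singular curves, the flow $\varphi^j_t$ has exactly
\[
4k_j\ \text{ periodic orbits of valence }3,\qquad 6n^2-6n-2k_j>0\ \text{ of valence }4 .
\]
The numbers $k_j$ are distinct, which proves item 2.

For item 3, divide the sum of the periods of the orbits of valence $3$ by the corresponding sum for valence $4$. Passing to a finite cover multiplies both sums by the degree. So this ratio is invariant under finite covers, rescaling of time and topological conjugacy. For $\varphi^j_t$ it equals $4k_j/(6n^2-6n-2k_j)$, and these values are distinct. The lifts of our flows to connected finite covers are transitive, since they are volume preserving Anosov flows. Item 3 therefore follows from Theorem \ref{thmBC}.

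For $j\ge1$, the group $\Gamma$ preserves the orientations of both circles, so $M_j$ is orientable. The wirings $\theta_0$ and $\theta_1$ split the labels differently, since the labels $1$ and $2$ are in the same class only for $\theta_1$. So some $g\in\Gamma$ reverses the orientation of $S^{(0)}$. As seen above, $g$ fixes a point of $\cO$. It thus preserves a component of $\cO\times\R$ and reverses its orientation. Hence $M_0$ is not orientable.
\end{proof}

\begin{thebibliography}{BFM25}

\bibitem[Abe95]{Abe95} R.~Abe, \emph{Geometric approach to rigidity of horocycles}, Tokyo J. Math. 18 (1995).

\bibitem[BFM25]{BFM25} T.~Barthelm\'e, S.~Fenley and K.~Mann, \emph{Reconstructing flows from the orbit space}, preprint, 2025.

\bibitem[BK05]{BK05} M.~Bonk and B.~Kleiner, \emph{Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary}, Geom. Topol. 9 (2005), 219--246.

\bibitem[Bou95]{Bourdon95} M.~Bourdon, \emph{Structure conforme au bord et flot g\'eod\'esique d'un $\mathrm{CAT}(-1)$-espace}, Enseign. Math. 41 (1995), 63--102.

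\bibitem[BM77]{BM77} R.~Bowen and B.~Marcus, \emph{Unique ergodicity for horocycle foliations}, Israel J. Math. 26 (1977), 43--67.

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BC25]{BC25} S.~Burniol Clotet, \emph{Rigidity of the unstable foliation}, arXiv:2511.22738.

\bibitem[Dal99]{Dalbo99} F.~Dal'Bo, \emph{Remarques sur le spectre des longueurs d'une surface et comptages}, Bol. Soc. Brasil. Mat. 30 (1999), 199--221.

\bibitem[FO87]{FO87} J.~Feldman and D.~Ornstein, \emph{Semi-rigidity of horocycle flows over compact surfaces of variable negative curvature}, Ergodic Theory Dynam. Systems 7 (1987), 49--72.

\bibitem[FMP26]{FMP26} S.~Fenley, K.~Mann and R.~Potrie, \emph{Exotic codimension one Anosov flows}, arXiv:2605.25082.

\bibitem[Gog26]{Gogolev26} A.~Gogolev, \emph{Rigidity from the strong unstable foliation for higher-dimensional Anosov and partially hyperbolic flows}, arXiv:2609.38787.

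\bibitem[Mar75]{Marcus75} B.~Marcus, \emph{Unique ergodicity of the horocycle flow: variable negative curvature case}, Israel J. Math. 21 (1975), 133--144.

\bibitem[Mar83]{Marcus83} B.~Marcus, \emph{Topological conjugacy of horocycle flows}, Amer. J. Math. 105 (1983), 623--632.

\bibitem[Pla72]{Plante72} J.~Plante, \emph{Anosov flows}, Amer. J. Math. 94 (1972), 729--754.

\bibitem[Rat82]{Ratner82} M.~Ratner, \emph{Rigidity of horocycle flows}, Ann. of Math. 115 (1982), 597--614.

\bibitem[Rob03]{Roblin03} T.~Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem[Sin72]{Sinai72} Ya.~Sinai, \emph{Gibbs measures in ergodic theory}, Russian Math. Surveys 27 (1972), no.~4, 21--69.

\end{thebibliography}
\end{document}
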